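\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title{Radiationless solutions to generic nonlinear Klein--Gordon equations\\ and soliton resolution without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the real nonlinear Klein--Gordon equation in three space dimensions, with no assumption on the symmetry or size of solutions. For a Baire generic nonlinearity, every localized radiationless solution is zero or a soliton, and every bounded solution splits along a sequence of times into solitons and a remainder tending to zero in $L^q$, $2<q<6$. For generic nonlinearities in an open set that allows solitons, the splitting holds for all large times. If there are no solitons, all bounded solutions scatter. The proof rests on showing that a slightly rough nonlinearity forces radiationless solutions to satisfy $|\partial_tU|\le|\nabla U|$.
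\end{abstract}

\section{Introduction}

We consider the Poincar\'e-invariant equation
\begin{equation}\label{kg}
\partial_t^2u-\Delta u+u=f(u),\qquad u(t,x)\in\R,\quad x\in\R^3,
\end{equation}
where, for a fixed $M>0$,
\begin{equation}\label{growth}
f\in C^1(\R),\qquad f(0)=0,\qquad |f'(u)|\le Mu^2 .
\end{equation}
Put $F(u)=\int_0^uf$, $\vec u=(u,\partial_tu)$ and $\HH=H^1\times L^2$, and let $S(t)$ be the free Klein--Gordon group. The \emph{norm} of a solution is $\sup_t\norm{\vec u(t)}_\HH$, and the solution is \emph{bounded} if its norm is finite. A \emph{soliton} is the image under a Poincar\'e transformation of a nonzero stationary solution $\phi\in H^1(\R^3)$.

Can anything other than a soliton stay together forever without radiating? We use the following notion.

\begin{definition}
A bounded solution $U$ on $\R\times\R^3$ is \emph{radiationless} if $S(-t)\vec U(t)\rightharpoonup0$ in $\HH$ both as $t\to+\infty$ and as $t\to-\infty$.
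\end{definition}

This class contains all solutions whose trajectory is precompact modulo translations. It also contains all local limits of a bounded solution as $t\to\infty$.

In Section~\ref{s-res} we prove the following for $f$ in a dense $G_\delta$ set.
\begin{itemize}
\item Every localized radiationless solution is zero or a soliton.
\item Every bounded solution resolves into finitely many solitons along a sequence of times.
\item If $\sup_{u<0}f(u)/u<1$, the resolution holds for all large times.
\item If $\sup_{u\ne0}2F(u)/u^2<1$, every finite energy solution scatters.
\end{itemize}
Theorem~\ref{t-main} is the precise statement. The main tool is Theorem~\ref{t-grad} in Section~\ref{s-grad}.

\medskip\noindent{\bf Soliton resolution conjecture.}
Komech conjectured that for a \emph{generic} Hamiltonian equation with a given symmetry group, the solitary waves attract all finite energy solutions \cite{Kom,CKK}; see also \cite{Sof}. His strategy is to classify radiationless solutions. It has been carried out for models without translation invariance, beginning with a nonlinearity concentrated at a point \cite{KK}. For translation-invariant equations with algebraic nonlinearities, Comech \cite{Com} classified the solutions with compact time spectrum. Compactness of the spectrum of radiationless solutions was left open. That paper is our starting point, but we make no assumption on the spectrum.

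For the undamped focusing Klein--Gordon equation, the dynamics is known below and slightly above the ground state energy \cite{IMN,NS}. The large data resolution theorems that we know of use damping, as in \cite{BRS}. For Schr\"odinger equations in high dimensions, Tao \cite{Tao} reduced the conjecture to the classification of almost periodic solutions; see \cite{HJW} for the present situation in dimension three. For the massless energy-critical wave equation, resolution without symmetry along a sequence of times is due to Duyckaerts, Jia, Kenig and Merle \cite{DJKM}. Chen, Holmer and Shen \cite{CHS} recently obtained it in dimension three along a subsequence of any sequence, and classified the solutions with the compactness property. With a mass term, a classification valid for all nonlinearities cannot be expected, as the next paragraph illustrates.

\medskip\noindent{\bf Breathers.}
The one-dimensional sine--Gordon equation has localized periodic solutions. Such solutions are known to be fragile \cite{Sig,Den,SW}, and small ones are absent for generic odd analytic nonlinearities \cite{GGSZ}. These results are perturbative. Ours applies at any amplitude and to any time dependence, including quasiperiodic and chaotic motion.

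\medskip\noindent{\bf Scattering.}
The classical large data scattering theorems \cite{MS,Bre} need a repulsivity condition, which in our notation includes $uf(u)\le2F(u)$. It fails whenever the nonlinearity is focusing at small amplitude. We show that, generically, coercivity of the energy is enough.

\medskip\noindent{\bf The method.}
Add to $f$ a small term $\la^{-s}g(u)\sin\la u$ with $\la$ large. It is a source with phase $\la U$, and it emits waves where $dU$ is a null covector. If $U$ is radiationless, each such wave has to be absorbed at another point of the same light ray. This forces $|U|$ to take exactly the same value at the two points. But the wave itself perturbs these two values with opposite signs, a contradiction. Most of the work lies in treating degenerate emission. The outcome is $|\partial_tU|\le|\nabla U|$. This gives a Kato inequality for the wave operator, and the classification follows by unique continuation.

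The principle that irregularities must radiate is familiar in linear scattering \cite{BPS}. Our linearization at high frequency is in the spirit of Bony \cite{Bon}, and the emitted waves are of the type studied in \cite{MU}. The passage from rigidity to resolution is a concentration-compactness argument, as in \cite{Tao}.

\medskip\noindent{\bf What is not proved.}
The field is real. Odd $f$ are allowed, which covers the real solutions of $\mathbf U(1)$-invariant equations, but not their complex solutions. Genericity refers to the spaces of Assumption~\ref{a-space}, and we make no claim about a particular equation such as the cubic one. When solitons are present, the remainder is shown to decay in $L^q$; we do not identify it with a free wave in $\HH$. The profiles and velocities may depend on the sequence of times.

\section{Radiationless solutions}\label{s-rad}

We write $z=(t,x)$, $\Box=\partial_t^2-\Delta$ and $P=\Box+1$. The Minkowski product of signature $(+,-,-,-)$ is $\ip{\cdot,\cdot}$, and $\zeta^\sharp$ is the vector dual to a covector $\zeta$. The spatial gradient is $\nabla$, and the spacetime differential is $d$.

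\subsection{Compactness and nonvanishing}

\begin{lemma}\label{l-comp}
Let $f_n$ and $f$ satisfy \eqref{growth}, with $f_n\to f$ locally uniformly. Suppose that either $U_n$ is radiationless for $f_n$, or $U_n=u(t_n+\cdot,x_n+\cdot)$, where $t_n\to\infty$ and $u$ solves \eqref{kg} for $t\ge0$. If the norms are at most $N$, a subsequence converges in $C_{\rm loc}(\R,L^q_{\rm loc})$, $q<6$, to a radiationless solution of \eqref{kg} of norm at most $N$.
\end{lemma}

\begin{proof}
Convergence to a solution follows from the Rellich and Arzel\`a--Ascoli theorems. Let $\chi$ be a free wave with $C_c^\infty$ data, and put $\omega_t(U)=\int(U_t\chi-U\chi_t)\,dx$. By dispersion, $|\partial_t\omega_t|=|\int f(U)\chi|\lesssim MN^3(1+|t|)^{-3/2}$. So $U$ is radiationless if and only if
\begin{equation}\label{weak}
|\omega_t(U)|\le C_\chi MN^3(1+|t|)^{-1/2}\qquad\text{for all }\chi\text{ and }t .
\end{equation}
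This passes to the limit. In the second case, the values of $\omega_t(U_n)$ at $t=-t_n$ and $t=+\infty$ are the pairings of $\vec\chi(-t_n,\cdot-x_n)$ with $\vec u(0)$ and with the weak limit of $S(-t)\vec u(t)$. Both tend to zero, so the limit again satisfies \eqref{weak}.
\end{proof}

\begin{lemma}\label{l-large}
(a) A bounded solution with $\norm{u(t)}_{L^4}\to0$ as $t\to\infty$ scatters, that is, $S(-t)\vec u(t)$ converges in $\HH$.

(b) There are $\eps_0,T_0>0$, depending only on $M$ and $N$, with the following property. If $U\ne0$ is radiationless of norm at most $N$, then every time interval of length $T_0$ contains a $t$ such that $\norm{U(t)}_{L^2(B_1(x))}>\eps_0$ for some $x$.
\end{lemma}

\begin{proof}
The Strichartz estimates (see e.g.\ \cite{IMN}) and H\"older's inequality give
\[
\norm{u}_{L^3L^6\cap L^{5/2}L^{20/3}}\lesssim\norm{\vec u(t_0)}_\HH+\norm{Pu}_{L^1L^2},\qquad
\norm u_{L^3L^6}^3\le\norm u_{L^\infty L^4}^{1/2}\norm u_{L^{5/2}L^{20/3}}^{5/2}.
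\]
On any interval where $\norm{u(t)}_{L^4}\le\eps\ll1$, a continuity argument therefore yields $\norm{f(u)}_{L^1L^2}\lesssim\eps^{1/2}$. This proves (a).

Suppose that (b) fails on $[-T_0,0]$. The $H^1$ bound makes $\norm{U(t)}_{L^4}$ small there, so $f(U)$ is small in $L^1L^2$. Consider the free wave with data $\vec U(-T_0)$ at time $-T_0$. By \eqref{weak}, its spatial mollification at any fixed scale is $O(T_0^{-1/2})$ uniformly for $t\ge0$. Hence for large $T_0$ this wave is small on $[0,\infty)$ in $L^\infty L^4$, and so in $L^3L^6$. The free wave with data $\vec U(0)$ is then also small in $L^3L^6$, and $U$ scatters. Since $U$ is radiationless, $\norm{\vec U(t)}_\HH\to0$. Conservation of energy gives $U=0$.
\end{proof}

\begin{definition}
A point $(t,x)$ as in Lemma~\ref{l-large}(b) is called \emph{large}. A radiationless solution of norm at most $N$ is \emph{$(N,R)$-localized} if any two large points with $|t-t'|\le2T_0$ satisfy $|x-x'|\le R$. It is \emph{localized} if this holds for some $N$ and $R$.
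\end{definition}

Being $(N,R)$-localized is preserved by the limits in Lemma~\ref{l-comp}. A solution on $\R\times\R^3$ whose trajectory is precompact modulo translations is radiationless by dispersion, and localized by continuity of the flow.

\begin{lemma}\label{l-light}
A bounded solution with $(\partial_t+\theta\cdot\nabla)U=0$, $|\theta|=1$, is zero.
\end{lemma}

\begin{proof}
We may write $U=w(x_1-t,x')$ with $w\in H^1(\R^3)$ and $-\Delta_{x'}w+w=f(w)$. For almost every $x_1$,
\[
\norm w_{H^1(\R^2)}^2\lesssim\norm w_{L^4(\R^2)}^4\lesssim\norm w_{L^2(\R^2)}^2\norm w_{H^1(\R^2)}^2 .
\]
So $\norm{w(x_1,\cdot)}_{L^2}$ omits an interval $(0,c)$. It is continuous and square integrable in $x_1$, hence zero.
\end{proof}

\subsection{Nonlinearities that vanish near zero}

\begin{proposition}\label{p-reg}
Let $f\in C^{s-1}$, $s\ge10$, satisfy \eqref{growth} and vanish on $[-\delta,\delta]$. Let $U$ be radiationless, and put $K=\{|U|\ge\delta\}$. Then:
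\begin{enumerate}
\item[(i)] $U\in C^{s-5}(\R^4)$, and $U$ is bounded together with these derivatives;
\item[(ii)] $K\subset\{|x|\le v|t|+C\}$ for some $v<1$;
\item[(iii)] for every $z$ and every null $\zeta\ne0$, $(z+\tau\zeta^\sharp,\zeta)\notin{\rm WF}(U)$ when $|\tau|$ is large.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a bound on light cones.} Let $w(x)=U(z_0\pm(|x|,x))$. Since $PU\in L^\infty L^2$, the linear flux estimate bounds the $H^1$ norm of $w$ on each ball of unit size. We claim that, uniformly in $z_0$ and $T\ge1$,
\begin{equation}\label{cone}
\int_{T\le|x|\le2T}(|\nabla w|^2+w^2)\,dx\le C .
\end{equation}
We may take $z_0=0$, the plus sign, and $T$ large. Put
\[
e=\tfrac12(U_t^2+|\nabla U|^2+U^2)-F(U),\qquad \pi=-U_t\nabla U,\qquad
\mathsf T_{ik}=\partial_iU\partial_kU+\delta_{ik}(U_t^2-e).
\]
Then
\begin{equation}\label{cons}
\partial_te+\operatorname{div}\pi=0,\qquad\partial_t\pi+\operatorname{div}\mathsf T=0 .
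\end{equation}
Integrate the first law, and the radial component of the second, over $\{T\le t\le2T,\ |x|\ge t\}$. The only bulk term is $(\tr\mathsf T-\mathsf T_{rr})/|x|$, and its integral is $O(1)$. So the integrals of $e-\pi_r$ and $\mathsf T_{rr}-\pi_r$ over the cone are $O(1)$. The first of them, and their sum, give
\begin{equation}\label{flux}
\int_{T\le|x|\le2T}\big(|\nabla w|^2+w^2-2F(w)\big)\le C,\qquad
\int_{T\le|x|\le2T}(\partial_rw)^2\le C .
\end{equation}

By Lemmas~\ref{l-comp} and~\ref{l-light}, for each $\eps>0$ there is $R$ such that $\norm U_{L^2(B_3(z))}\ge\eps$ implies $\norm{(\partial_t+\theta\cdot\nabla)U}_{L^2(B_R(z))}\ge1/R$ for all unit $\theta$. On such a ball centred on our piece of cone, $x/|x|$ varies by $O(R/T)$. The second bound in \eqref{flux}, applied to time translates of the cone, bounds the integral of $(U_t+U_r)^2$ over the union of these balls.

Divide the annulus into cells of unit size. By the preceding paragraph and the trace inequality, $\norm w_{L^2}\ge\eps'$ on at most $C(\eps')$ cells. On each remaining cell,
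\[
\int|F(w)|\lesssim\norm w_{L^2}\norm w_{H^1}^3\lesssim\eps'\norm w_{H^1}^2 .
\]
For small $\eps'$ these terms are absorbed in \eqref{flux}, and \eqref{cone} follows.

\emph{Step 2: Kirchhoff's formula.} The retarded and advanced fundamental solutions of $P$ are
\[
G_\pm=\frac{1_{\pm t>0}}{4\pi}\Big(\frac{\delta_0(|t|-|x|)}{|x|}-1_{|t|>|x|}\frac{J_1(\rho)}\rho\Big),\qquad\rho^2=t^2-|x|^2,
\]
and $|J_1(\rho)/\rho|\lesssim(1+\rho)^{-3/2}$. For $k=2,3$ and $T\ge1$,
\begin{equation}\label{tail}
\int_{|t'|\ge T}|U(z-z')|^k\,d|G_\pm|(z')\lesssim T^{-1/2}.
\end{equation}
Indeed, consider $|t'|\sim T$. The measure on the cone contributes $O(T^{-1})$ by \eqref{cone}. The region $|x'|\le|t'|/2$ contributes $O(T^{-3/2}T)$. The rest is foliated by the cones $|t'|-|x'|=\sigma$ and contributes at most $C\int_0^{T}(T\sigma)^{-3/4}d\sigma$.

Since $U$ is radiationless, Duhamel's formula now gives $U=G_\pm*f(U)$. The part $|t'|\le1$ is bounded because $w\in L^6_{\rm loc}$ and $1/|x|\in L^2_{\rm loc}$. So $U$ is bounded. The part $|t'|\le T$ is uniformly continuous in $z$, because the traces $w$ depend uniformly continuously on $z_0$ in $L^2_{\rm loc}$. So $U$ is uniformly continuous. In particular, $K$ is compact over bounded time intervals.

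\emph{Step 3: proof of (i).} By uniform continuity, \eqref{tail} also holds with $|U|^k$ replaced by the indicator function of the $2$-neighbourhood of $K$. Suppose that $U$ lies in the uniformly local space $H^\sigma_{\rm ul}(\R^4)$, where $1\le\sigma\le s-2$. Then so does $f(U)$, which is supported in $K$. Cut $G_+$ smoothly at $t'\sim T$. The far part of $G_+*f(U)$ is $O(T^{-1/2})$ in $H^\sigma_{\rm ul}$. By the energy estimate, the near part is $O(T^C)$ in $H^{\sigma+1}_{\rm ul}$. Interpolation gives $U\in H_{\rm ul}^{\sigma+c}$ with a fixed $c>0$. Iterating, we reach $H^{s-2}_{\rm ul}$, which implies (i).

\emph{Step 4: proof of (ii).} The parts $|t'|\le t_*$ and $|t'|\ge T_*$ of $G_\pm*f(U)$ are less than $\delta/3$ if $t_*$ is small and $T_*$ is large. So each point of $K$ has another point of $K$ in its causal future, and one in its causal past, with time difference in $[t_*,T_*]$.

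Consider a future-directed chain $z_0,\dots,z_k$ of such points. The quantity $t_i-t_0-|x_i-x_0|$ is nondecreasing. If it is at most $1$ for $i=k$, the whole chain lies within distance $1$ of the cone from $z_0$. For a large fixed $k$ this contradicts \eqref{cone} and uniform continuity. Thus $k$ consecutive steps have mean speed at most $1-1/(kT_*)$. Following a chain from any point of $K$ to a bounded time proves (ii).

\emph{Step 5: proof of (iii).} Let $z$ range over a bounded set. By (ii), sources in $K$ at distant times lie in a region where every derivative of the kernel is $O(|t'|^{-3/2})$. Their contribution to $G_\pm*f(U)$ is smooth. Singularities of the remaining part lie over $K$ or on null half-lines issuing from $K$, directed to the future for $G_+$ and to the past for $G_-$. A null line meets $K$ in a compact set. Using $G_+$ at its past end and $G_-$ at its future end gives (iii).
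\end{proof}

\section{Spacelike gradient theorem for rough nonlinearities}\label{s-grad}

Fix $\delta>0$ and an integer $s$. For each compact interval $I\subset(\delta,\infty)$ with distinct rational endpoints, choose an even smooth function $g\ge0$ supported in $I\cup(-I)$ and positive in the interior. Let $g_1,g_2,\dots$ list these functions, each infinitely often.

\begin{definition}\label{d-rough}
Let $f_0\in C^\infty(\R)$ vanish on $[-\delta,\delta]$. A function satisfying \eqref{growth} is \emph{$(s,\delta)$-rough} if it has the form
\[
f=f_0+\sum_{j\ge1}h_j,\qquad h_j(u)=\la_j^{-s}g_j(u)\sin\la_ju,
\]
where $1=\la_0<\la_1<\dots\to\infty$ and, with $f_j=f_0+h_1+\dots+h_j$,
\[
\norm{h_j}_{C^{s-1}}\le2^{-j}\la_{j-1}^{-2s},\qquad\norm{f_{j-1}}_{C^j([-j,j])}\le\log\la_j .
\]
\end{definition}

Both inequalities hold once $\la_j$ is large enough in terms of its predecessors. For a solution $U$, put
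\[
Q=\ip{dU,dU}=U_t^2-|\nabla U|^2,\qquad L=(dU)^\sharp=U_t\partial_t-\nabla U\cdot\nabla .
\]
Thus $LU=Q$.

\begin{theorem}[Spacelike gradient theorem]\label{t-grad}
There is an absolute constant $s_0$ with the following property. If $f$ is $(s,\delta)$-rough with $s\ge s_0$, then every radiationless solution satisfies $Q\le0$ wherever $|U|>\delta$.
\end{theorem}

In the rest of this section, $f$ and $U$ are as in the theorem. \emph{Regular} means of class $C^{s-c}$ for an absolute constant $c$. Every construction below loses a bounded number of derivatives, and this determines $s_0$.

\subsection{The null set}

The set $A=\{c:|c|>\delta,\ f(c)\ne c,\ f(-c)\ne-c\}$ is open and dense in $\{|c|>\delta\}$. Indeed, $f(u)-u$ vanishes on no interval in this range: its integral against $g(u)\sin\la_ju$ over a component of $\supp g$ has exact order $\la_j^{-s}$ when $g_j=g$ and $j\to\infty$. Put
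\[
\Gamma=\{Q=0,\ dU\ne0,\ U\in A\}.
\]

\begin{lemma}\label{l-cover}
The set $\Gamma$ is contained in a countable union of regular hypersurfaces. In particular, it has measure zero.
\end{lemma}

\begin{proof}
It suffices to show that at each point of $\Gamma$ some derivative of $Q$ of order at most $5$ is nonzero. Then the hypersurfaces $\{\partial^\alpha Q=0,\ d\partial^\alpha Q\ne0\}$, $|\alpha|\le4$, cover $\Gamma$.

The matrix $H=(\partial^a\partial_bU)$ satisfies
\[
LH=-H^2+\tfrac12(\partial^a\partial_bQ),\qquad\tr H=f(U)-U,\qquad L\tr H=(f'(U)-1)Q .
\]
By induction, $\tr H^k$ for $2\le k\le5$ is a linear combination, with regular coefficients, of derivatives of $Q$ of order at most $k$. If all these derivatives vanish at a point, then $\tr H^2=\dots=\tr H^5=0$ there, so the $4\times4$ matrix $H$ is nilpotent. Hence $f(U)=U$, contrary to $U\in A$.
\end{proof}

\subsection{The high-frequency part}

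Fix $g$ from the list with $\supp g\subset A$, and let $\la=\la_j\to\infty$ along the indices with $g_j=g$. We call a quantity \emph{negligible} if it is $O(\la^{-10})$. Put $\mu=\la^{1-1/s}$. A function is \emph{slow} if its derivatives of each order $k$ are $O(\la^C\mu^k)$, with $C$ independent of $k$.

Let $U^\flat$ be a smooth cutoff of $U$ to spacetime frequencies $\lesssim\mu$, and put
\[
W=\la^s(U-U^\flat),\qquad V=f'(U).
\]
Proposition~\ref{p-reg}(i) gives $\partial^\alpha W=O(\la^{6+|\alpha|})$ for $|\alpha|\le s-6$. Taylor's formula and Definition~\ref{d-rough} give
\begin{equation}\label{W}
(P-V)W=g(U)\sin\la U+\la^s\big(f_{j-1}(U^\flat)-PU^\flat\big)+O_{C^{10}}(\la^{-s/2}).
\end{equation}
The second term on the right is slow. By \eqref{W} itself it is $O(\la^8)$.

Finite smoothness causes no difficulty in estimates for $W$. Mollifying a regular amplitude or phase at scale $\la^{-1/3}$ changes it, and any fixed number of its derivatives, by $O(\la^{-s/4})$. The functions against which we integrate are bounded by an absolute power of $\la$. In particular, the slow term is negligible in every integral with a nonstationary phase of frequency $\la$.

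Microlocal estimates below are semiclassical, with parameter $1/\la$. They are measured in the semiclassical $H^2$ norm, on the fibre-compactified phase space \emph{minus the zero section}. The null bicharacteristics are the lines $(z+\tau\zeta^\sharp,\zeta)$ with $\ip{\zeta,\zeta}=0$. We use two standard estimates for a polynomially bounded family $w$ \cite[Theorems E.33 and E.47]{DZ}.
\begin{itemize}
\item If $Pw=O(\la^{-a})$ near a non-null point, then $w=O(\la^{-a-2})$ there.
\item If $Pw=O(\la^{-a})$ along a compact segment of a null bicharacteristic, and $w=O(\la^{-a-1})$ near one endpoint, then $w=O(\la^{-a-1})$ along the segment.
\end{itemize}
The constants in the conclusions depend linearly on those in the hypotheses. Put
\[
\Lambda=\{(z,\pm dU(z)):U(z)\in\supp g\}.
\]

\begin{lemma}\label{l-micro}
(a) Microlocally everywhere, $W=o(\la^{-1})$.

(b) $W$ is negligible near a non-null point outside $\Lambda$. It is negligible near a null point if one of the two closed half-bicharacteristics from that point misses $\Lambda$. In particular, it is negligible at fibre infinity.

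(c) If $dQ\ne0$ wherever a given null bicharacteristic meets $\Lambda$, then $W=O(\la^{-3/2})$ along that bicharacteristic.
\end{lemma}

\begin{proof}
By Proposition~\ref{p-reg}(iii), $W=O(\la^{-\infty})$ far out on both ends of each null bicharacteristic. The source $g(U)\sin\la U$ is $O(1)$, and it is negligible off $\Lambda$. Treat $VW$ as a further source. Each use of the two estimates improves its contribution by a factor $\la^{-1}$. A bounded number of iterations proves (b), and (a) with $O$ in place of $o$. At non-null points we get $O(\la^{-2})$.

Near a null bicharacteristic, only points with $|dU|$ bounded below matter. Split the source with a cutoff $\chi(Q/\eps)$, where $\chi\in C_c^\infty$ equals $1$ near $0$. By Lemma~\ref{l-cover}, the norm of the part near $\{Q=0\}$ has an upper limit that tends to zero with $\eps$. The other part equals
\[
P\Big(-\frac{1-\chi(Q/\eps)}{\la^2Q}\,g(U)\sin\la U\Big)+O_\eps(\la^{-1}),
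\]
so it contributes $O_\eps(\la^{-2})$. This proves (a).

For (c), it suffices to show that $G_+*B=O(\la^{-3/2})$ in $L^2_{\rm loc}$ when $B=ae^{i\la U}$ and $a$ is supported close to a point of $\Gamma$ with $dQ\ne0$. Indeed, after finitely many such terms and their conjugates are subtracted from $W$, the source along the bicharacteristic is $O(\la^{-1})$, by (a).

After a Lorentz transformation, $\nabla Q\ne0$ at the point. Put $D=(1-\Delta)^{1/2}$. The factor $D^{-1}$ in Duhamel's formula gives $\la^{-1}$, so we need
\[
\Big\Vert\int^te^{\mp i\tau D}B(\tau)\,d\tau\Big\Vert_{L^2}^2
=\iint\big(e^{\pm i\sigma D}B(\tau),B(\tau+\sigma)\big)_{L^2}\,d\sigma\,d\tau=O(\la^{-1}).
\]
By geometric optics for short times, the inner product is, up to $O(\la^{-1})$, an oscillatory integral in $x$ with phase $\la\sigma(\pm|\nabla U|-U_t+O(\sigma))$. For one sign the last factor is nonzero, and we integrate by parts in $\sigma$. For the other sign it has nonzero spatial gradient, and the $x$-integral is $O((1+\la|\sigma|)^{-2})$. Both cases give the required bound.
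\end{proof}

\subsection{Sheets and traces}

A \emph{sheet} is a regular embedding $y\mapsto z(y)$ of a small ball of $\R^3$ into $\Gamma$, together with a sign $\sigma$ such that $\sigma U(z(y))=y_1$. The function $g(u)\sin\la u$ is odd, so \eqref{W} has the same form for $(\sigma U,\sigma W)$. \emph{Near a sheet we therefore write $U,W,L$ for $\sigma U,\sigma W,\sigma L$.} We put $p(y)=dU(z(y))$.

A sheet is \emph{transversal} if $L$ is nowhere tangent to it. Any regular hypersurface in $\Gamma$ transversal to $L$ is locally a sheet, since $dU$ is not conormal to it. \emph{Shrinking} a sheet means restricting it to a smaller ball, not necessarily concentric.

For a regular compactly supported function $b$, put
\[
[w]_b=\int w(z(y))\,e^{-i\la y_1}b(y)\,dy .
\]
We omit $b$ in statements valid for every $b$ under consideration. The oscillation in $y_1$ removes the zero section. Thus Lemma~\ref{l-micro}(a) and the trace theorem give, on every sheet,
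\begin{equation}\label{trace}
[W]=o(\la^{-1/2}).
\end{equation}

The next lemma turns an exact geometric coincidence into a linear constraint on $W$.

\begin{lemma}\label{l-lin}
Let $z_1(y),z_2(y)$ be sheets over the same ball, and let $\beta(y)\in\R^k$ be regular. Let $\Psi$ be a polynomial in $z_1,z_2,\beta$ and in the $2$-jets of $U$ at $z_1$ and $z_2$. Suppose that $\Psi$, as a function of $(z_1,z_2,\beta)$, vanishes together with its differential at all points $(z_1(y),z_2(y),\beta(y))$. Then $[\Psi'W]$ is negligible, where $\Psi'$ is the linearization with respect to $U$.
\end{lemma}

\begin{proof}
Mollify $z_1,z_2,\beta$ at frequency $\mu$. This changes them by $O(\la^{c-s})$, so $\Psi=O(\la^{2c-2s})$ at the mollified points. Substitute $U=U^\flat+\la^{-s}W$, expand, and multiply by $\la^s$. The term without $W$ is a slow function of $y$. The linear term is $\Psi'W+O(\la^{c'-s})$, and the rest is $O(\la^{c'-s})$, with $c'$ absolute. So $\Psi'W$ is slow up to a negligible error.
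\end{proof}

We will use the formulas
\begin{equation}\label{linQ}
Q'W=2LW,\qquad(LQ)'W=2L^2W+\ip{dQ,dW}.
\end{equation}
For $Z=e^{-i\la U}W$ we also have
\begin{equation}\label{conj}
e^{-i\la U}(P-V)W=(P-V)Z+2i\la LZ+i\la(\Box U)Z-\la^2QZ .
\end{equation}

Now consider a transversal sheet. Take coordinates $(\eta,y)$ with $\eta=0$ and $L\eta=1$ on the sheet. Write $dz=J\,d\eta\,dy$, and put $\gamma=\ip{d\eta,d\eta}$ on the sheet. Where $\gamma\ne0$, there is a second null covector restricting to $dy_1$, the \emph{reflected} covector
\[
q=p-2\gamma^{-1}d\eta,\qquad\ip{q,d\eta}=-1 .
\]
For $r\in\{p,q\}$, solve $\ip{d\Phi_r,d\Phi_r}=0$ with $\Phi_r=y_1$ and $d\Phi_r=r$ on the sheet. Solve $2\ip{d\Phi_r,da}+a\Box\Phi_r=0$ with $aJ=b$ on the sheet. Put $\psi_r=\chi(\eta)\,a\,e^{-i\la\Phi_r}$, where $\chi$ cuts off to a thin collar and equals $1$ near $0$. Green's formula on $\{\pm\eta>0\}$ gives
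\begin{align}
\mp\big([(\gamma L+2i\la)W]_b+[W]_{b'}\big)&=\int_{\pm\eta>0}\psi_p\,g(U)\sin\la U\,dz+\la I_p^\pm+o(\la^{-1}),\label{Gp}\\
\mp\big([\gamma LW]_b+[W]_{b''}\big)&=\int_{\pm\eta>0}\psi_q\,g(U)\sin\la U\,dz+\la I_q^\pm+o(\la^{-1}).\label{Gq}
\end{align}
Here $b',b''$ are independent of $\la$ and supported in $\supp b$. The term $I_r^\pm$ is the integral of $We^{-i\la\Phi_r}$ against a regular amplitude supported where $\pm\eta>0$ and $a\chi'\ne0$.

To check the boundary terms, note that $(d\eta)^\sharp-\gamma L$ is tangent to the sheet and maps $y_1$ to $1$. Integration by parts turns it into multiplication by $i\la$, up to a term $[W]$. The derivative of $\psi_r$ supplies a further $i\la\ip{r,d\eta}$. In the interior, $(P-V)\psi_r$ consists of the term giving $\la I_r^\pm$ and of $e^{-i\la\Phi_r}$ times a fixed amplitude. The latter contributes $o(\la^{-1})$ by Lemma~\ref{l-micro}(a).

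\subsection{Partners}

Consider a transversal sheet and $r\in\{p,q\}$. An \emph{$r$-partner} of $y$ is a point $z'$ such that
\[
z'\in z(y)+\R\,r(y)^\sharp,\qquad dU(z')=\pm r(y),\qquad|U(z')|=|y_1| .
\]
The point $z(y)$ is a $p$-partner of $y$, but not a $q$-partner. By Proposition~\ref{p-reg}(ii), these lines meet $K$ in a fixed compact set when $y$ is near a given $y^0$. Consequently:
\begin{itemize}
\item[$(*)$] As $y\to y^0$ and $\supp g$ shrinks to $\{\pm y_1^0\}$, the points where the bicharacteristic through $(z(y),r(y))$ meets $\Lambda$ accumulate only over $r$-partners of $y^0$.
\end{itemize}
We say that $g$ and $b$ are \emph{concentrated at $y^0$} if their supports are sufficiently close to $\{\pm y^0_1\}$ and $y^0$, and $g(y_1^0)>0$.

\begin{lemma}\label{l-partner}
There is $y^0$ such that every $r$-partner $z'$ of $y^0$ extends to a sheet $z'(y)$, defined near $y^0$, which consists of $r$-partners of $y$ and has covector $r(y)$. Moreover:
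\begin{enumerate}
\item[(i)] each of $dQ$ and $LQ$ is either nonzero at $z'$ or identically zero on this sheet near $z'$;
\item[(ii)] if $dQ\equiv0$ on this sheet, the sheet is transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink the given sheet so that lines with direction close to $r^\sharp$ cross it at most once, and transversally. Let $\Sigma$ be one of the hypersurfaces in Lemma~\ref{l-cover}. Consider the open set of $z'\in\Sigma$ with $U(z')\in A$ for which the line $z'+\R\,dU(z')^\sharp$ has such a direction and crosses the sheet. On this set let $Y(z')$ be the parameter of the crossing point. This is a regular map between three-dimensional manifolds.

Three subsets of its domain are relatively closed: the set of $z'$ that are $r$-partners of $Y(z')$, the set $\{dQ=0\}$, and the set $\{LQ=0\}$. Their boundaries are nowhere dense. The critical values of $Y$ form a $\sigma$-compact null set, and elsewhere $Y$ is a local diffeomorphism. So the critical values and the images of the three boundaries are meagre. Choose $y^0$ outside all these sets, for all $\Sigma$.

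Each partner of $y^0$ then extends by a local inverse of $Y$, and (i) holds. Write $z'(y)=z(y)+\tau(y)r^\sharp$, and choose the sign $\sigma$ with $\sigma\,dU(z')=r$. Since $r$ is null, it annihilates every $y$-derivative of $\tau r^\sharp$. Therefore $d(\sigma U(z'(y)))=dy_1$. Together with $|U(z'(y))|=|y_1|$, this gives $\sigma U(z'(y))=y_1$. So $z'(y)$ is a sheet.

If $dQ=0$, then $dU$ has zero derivative in the direction $L$. If $L$ were also tangent to $\Sigma$, it would lie in the kernel of $dY$. This proves (ii).
\end{proof}

Suppose that two sheets have the same covector $p(y)$ and that $z_2-z_1=\tau p^\sharp$ with $\tau\ne0$. Lemma~\ref{l-lin} applies to
\[
\Psi_0=U(z_2)-U(z_1)-\beta\ip{z_2-z_1,z_2-z_1},\qquad\beta=1/(2\tau).
\]
It shows that
\begin{equation}\label{equal}
[W]_b\ \text{ has the same value on both sheets, up to a negligible error.}
\end{equation}

\begin{lemma}\label{l-refl}
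Consider a transversal sheet with $\gamma\ne0$. Suppose that $\Theta\in\{Q,LQ\}$ satisfies $\Theta=0$ and $d\Theta\ne0$ on it. After shrinking the sheet, one of the following holds:
\begin{enumerate}
\item[(a)] $[\Theta'W]=o(\la^{-1/2})$;
\item[(b)] for $g$ and $b$ concentrated at any point,
\[
[\gamma LW]_b+[W]_{b''}=-\frac1{4\la}\int\gamma\,g(y_1)\,b\,dy+o(\la^{-1}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take $y^0$ from Lemma~\ref{l-partner} with $r=q$, and call the given sheet $z_1(y)$. If $y^0$ has a $q$-partner, let $z_2=z_1+\tau q^\sharp$ be its sheet. Define $\beta'\ne0$ by $\beta'd\Theta=p-q$. Lemma~\ref{l-lin} applies to $\Psi_0+\beta'\Theta(z_1)$, and \eqref{trace} on the two sheets gives (a).

Otherwise no $y$ near $y^0$ has a $q$-partner. By $(*)$ and Lemma~\ref{l-micro}(b), $I_q^-$ is negligible. On the sheet, $U-\Phi_q=0$ and $\partial_\eta(U-\Phi_q)=2/\gamma$. Integration by parts in \eqref{Gq} gives (b).
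\end{proof}

\subsection{Exclusion of degenerate sheets}

\begin{lemma}\label{l-deg}
There is no transversal sheet on which $dQ\equiv0$.
\end{lemma}

\begin{proof}
Suppose there is one. Lemma~\ref{l-lin} with $\Psi=Q$ shows that $[LW]$ is negligible. Since $d\Phi_p$ is null, $d(U\pm\Phi_p)\ne0$ off the set $\{Q=0\}$, which has measure zero. So the integral in \eqref{Gp} is $o(1)$. Also $\la I_p^\pm=o(1)$ by Lemma~\ref{l-micro}(a). Hence
\begin{equation}\label{small}
[LW]=O(\la^{-10}),\qquad[W]=o(\la^{-1}).
\end{equation}

On the sheet we have $L^kZ=e^{-i\la U}L^kW$ for $k\le2$. There $\Box Z-\gamma L^2Z$ is a sum of tangential operators applied to $Z$ and $LZ$. Restrict \eqref{conj} to the sheet and integrate against $b$. Equations \eqref{W} and \eqref{small} give
\begin{equation}\label{second}
[\gamma L^2W]_b=\frac1{2i}\int g(y_1)\,b\,dy+o(1).
\end{equation}
In particular, $\gamma\ne0$ after shrinking.

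Put $\Theta=LQ$. On the sheet, $\Theta=0$ and $\Theta'W=2L^2W$. If $d\Theta\equiv0$ there, Lemma~\ref{l-lin} contradicts \eqref{second}. So after shrinking, Lemma~\ref{l-refl} applies. Its alternative (a) contradicts \eqref{second}, and its alternative (b) contradicts \eqref{small}.
\end{proof}

\subsection{Exclusion of nondegenerate sheets}

\begin{lemma}\label{l-nondeg}
We have $LQ=0$ on $\Gamma$.
\end{lemma}

\begin{proof}
Call a sheet \emph{nondegenerate} if $LQ\ne0$ on it. Such a sheet is transversal. If the lemma fails, a piece of $\{Q=0\}$ is a nondegenerate sheet.

\emph{Step 1: the emitted wave.} Any nondegenerate sheet can be shrunk so that $[\gamma LW]=o(\la^{-1/2})$ for concentrated $g$ and $b$. This is trivial if $\gamma\equiv0$. Otherwise it follows from Lemma~\ref{l-refl} with $\Theta=Q$, and \eqref{trace}.

We have $U-\Phi_p=\alpha\eta^2+O(\eta^3)$ with $\alpha=LQ/4\ne0$. Stationary phase on a half-line in \eqref{Gp} gives, for each choice of sign,
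\begin{equation}\label{emit}
[W]_b=\pm c(b)\la^{-3/2}+O(|I_p^\pm|)+o(\la^{-3/2}),\qquad
c(b)=\frac{e^{i\frac\pi4\operatorname{sgn}\alpha}}8\int\sqrt{\frac\pi{|\alpha|}}\;g(y_1)\,b\,dy .
\end{equation}
If $b\ge0$ and $gb\not\equiv0$, then $\operatorname{Re}c(b)>0$, whatever the sign of $\alpha$.

Take a sheet on which \eqref{emit} holds, and take $y^0$ from Lemma~\ref{l-partner} with $r=p$. By Lemma~\ref{l-deg}, $dQ\ne0$ at all $p$-partners of $y^0$. Concentrate $g$ and $b$ at $y^0$. By $(*)$ and Lemma~\ref{l-micro}(c), $W=O(\la^{-3/2})$ along the bicharacteristics through $(z(y),p(y))$ for $y$ near $y^0$. By \eqref{emit} and \eqref{equal},
\begin{equation}\label{sharp}
[W]=O(\la^{-3/2})\qquad\text{on each partner sheet.}
\end{equation}

\emph{Step 2: no partner is glancing.} Suppose that $LQ\equiv0$ on a partner sheet. This sheet is locally $\{Q=0\}$. Its conormal $dQ$ is orthogonal to the null covector $p$ and not parallel to it, so $dQ$ is spacelike.

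Write $LQ=\beta Q$ near the sheet, and apply Lemma~\ref{l-lin} to $\Psi=LQ-\beta Q$. By \eqref{linQ}, $[2L^2W+\ip{dQ,dW}-2\beta LW]$ is negligible. The field $L$ is tangent to the sheet and $Ly_1=0$. Integrating by parts and using \eqref{sharp}, we obtain
\begin{equation}\label{normal}
[\ip{dQ,dW}]=O(\la^{-3/2}).
\end{equation}

Use Gaussian normal coordinates $(\eta,y)$, oriented so that $Q=-\kappa(y)^3\eta+O(\eta^2)$ with $\kappa>0$. The principal part of $\Box$ is $-\partial_\eta^2$ plus tangential derivatives. Also $L\eta=O(\eta)$, and $\partial_\eta U=0$ on the sheet. The right side of \eqref{conj} is $(-\partial_\eta^2+\la^2\kappa^3\eta)Z+\mathcal RZ$, which defines $\mathcal R$. Integrate it over $\eta>0$, with measure $d\eta\,dy$, against
\[
\psi=b(y)\chi(\eta)\operatorname{Ai}(\la^{2/3}\kappa\eta),\qquad b\ge0,\quad b(y^0)>0 .
\]
Up to negligible errors the Airy operator leaves only boundary terms. They are $O(\la^{2/3-3/2})$ by \eqref{sharp} and \eqref{normal}.

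The function $\mathcal R^t\psi$ and its $y$-derivatives have size $O(\la)$ and decay rapidly beyond $\eta\sim\la^{-2/3}$. So their $L^2$ norms are $O(\la^{2/3})$. The pairing with $Z$ therefore sees $W$ only at fibre infinity and at covectors over the sheet that restrict to $dy_1$. Among the latter, only $p$ is null or lies in $\Lambda$. Thus $W=O(\la^{-3/2})$ near all these points, and this term is also $O(\la^{-5/6})$.

On the other hand, \eqref{W} and $\int_0^\infty\operatorname{Ai}=1/3$ show that the whole integral equals
\[
\frac{\la^{-2/3}}{6i}\int\frac{g(y_1)\,b}{\kappa}\,dy+o(\la^{-2/3}).
\]
This is a contradiction.

\emph{Step 3: the first and the last partner.} All partners of $y^0$ thus lie on nondegenerate sheets. At each of them $Q$ has a simple zero along the line. By compactness there are finitely many, and the partners of nearby $y$ are exactly the points $z'(y)$ of these sheets.

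Order the sheets in the direction $p^\sharp$. Shrink them so that \eqref{emit} holds on the first and on the last, which may coincide. Concentrate $g$ and $b\ge0$ at a point of the remaining ball, with $b$ positive there. By $(*)$ and Lemma~\ref{l-micro}(b), $I_p^-$ is negligible for the first sheet and $I_p^+$ is negligible for the last. So $\la^{3/2}\operatorname{Re}[W]_b$ has a negative limit on the first sheet and a positive limit on the last. This is absurd if the two coincide, and it contradicts \eqref{equal} otherwise.
\end{proof}

\subsection{Proof of the spacelike gradient theorem}

\begin{proof}[Proof of Theorem~\ref{t-grad}]
Suppose that $Q(z_0)>0$ and $|U(z_0)|>\delta$. Take $v$ from Proposition~\ref{p-reg}, a number $v'\in(v,1)$, and $x'\ne x_0$. Put
\[
\ell=|x-x'|^2-v'^2(t-t_0)^2 .
\]
Then $\ell(z_0)>0$, the set $K\cap\{\ell\ge0\}$ is compact, and $d\ell$ is spacelike where $\ell>0$.

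Since $dU(z_0)\ne0$, Sard's theorem lets us move $z_0$ slightly so that $U(z_0)$ lies in an open interval $I\Subset A$ containing no critical value of $U$ on that compact set. Choose $\varphi\le0$ smooth on $I$, zero at $U(z_0)$, and tending to $-\infty$ at the endpoints. Let $\mathcal D$ be the closure of $\{Q>0\}$ in $\{U\in I\}$. The function $\ell+\varphi(U)$ attains a positive maximum on $\mathcal D$ at some $z_*$. If $Q(z_*)>0$, then $d\ell=-\varphi'dU$ is not spacelike. Hence $z_*\in\Gamma$.

In a small flow box of $L$ around $z_*$, no flow line carries both signs of $Q$. Otherwise an open set of flow lines would meet $\Gamma$. Project the hypersurfaces of Lemma~\ref{l-cover} along the flow. As in Lemma~\ref{l-partner}, the theorems of Sard and Baire then show that $\Gamma$ contains a transversal sheet. On it $Q=LQ=0$ by Lemma~\ref{l-nondeg}, so $dQ=0$. This contradicts Lemma~\ref{l-deg}.

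Since $\Gamma$ has empty interior, it follows that the flow line through $z_*$ stays in $\mathcal D$. At $z_*$ we have $L^2\varphi(U)=\varphi''Q^2+\varphi'LQ=0$. Therefore
\[
0\ge L^2\ell=2(1-v'^2)|\nabla U|^2+\tfrac12\ip{dQ,d\ell},
\]
and $\ip{dQ,d\ell}<0$. In particular $dQ\ne0$, and $\mathcal D=\{Q\ge0\}$ near $z_*$. Maximality gives $d\ell+\varphi'dU=-c\,dQ$ with $c\ge0$. But $dQ$ is orthogonal to the null covector $dU$, so $\ip{dQ,dQ}\le0$. Hence $\ip{dQ,d\ell}=-c\ip{dQ,dQ}\ge0$, a contradiction.
\end{proof}

\section{Soliton resolution for the nonlinear Klein--Gordon equation}\label{s-res}

We recall two classical results. The first is a case of unique continuation across strongly pseudoconvex surfaces.

\begin{theorem}[{\cite[Section 28.3]{Hor}}]\label{t-ucp}
Let $w\in H^1_{\rm loc}(\R^4)$ satisfy $|\Box w|\le C|w|$, and put $\ell=|x-x'|^2-(t-t')^2/4$. If $w=0$ on $\{\ell>c\}$ for some $c>0$, then $w=0$ near $\{\ell=c\}$.
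\end{theorem}

\begin{theorem}[Support theorem {\cite[Chapter I]{Hel}}]\label{t-supp}
If a rapidly decreasing continuous function on $\R^3$ has zero integral over every plane that misses a closed ball, then it vanishes outside that ball.
\end{theorem}

\begin{assumption}\label{a-space}
$\mathcal X$ is one of the following complete metrizable spaces.
\begin{enumerate}
\item The functions $f\in C^\infty(\R\setminus\{0\})$ satisfying \eqref{growth}. Here $f_n\to f$ means that $f_n'-f'\to0$ uniformly on $\R$ and $f_n\to f$ in $C^\infty_{\rm loc}(\R\setminus\{0\})$.
\item The functions $f\in C^\infty(\R)$ satisfying \eqref{growth} and vanishing to infinite order at $0$. Here we also require convergence in $C^\infty_{\rm loc}(\R)$.
\item The odd functions in either of these spaces.
\end{enumerate}
\end{assumption}

\begin{example}
For $M\ge3$, the first space contains the focusing cubic $f(u)=u^3$. So the theorem below applies to arbitrarily small odd perturbations of the cubic equation.
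\end{example}

\begin{example}
The condition
\begin{equation}\label{oneside}
\sup_{u<0}f(u)/u<1
\end{equation}
defines an open subset $\mathcal O\subset\mathcal X$. It holds for $f(u)=\max(u,0)^3$. This nonlinearity and all nearby ones have solitons \cite{BL}.
\end{example}

\begin{example}
The condition
\begin{equation}\label{coercive}
\sup_{u\ne0}2F(u)/u^2<1
\end{equation}
is also open. It holds for $f(u)=u^3/(1+u^4)$, which violates the repulsivity condition.
\end{example}

\begin{definition}
A solution $u$ \emph{resolves along} $t_n\to\infty$ if there are $J\ge0$, solitons $U_1,\dots,U_J$, and points $x_{j,n}$ with $|x_{i,n}-x_{j,n}|\to\infty$ for $i\ne j$, such that
\begin{equation}\label{resolve}
\sup_{|\tau|\le T}\Big\Vert u(t_n+\tau)-\sum_{j=1}^JU_j(\tau,\cdot-x_{j,n})\Big\Vert_{L^q(\R^3)}\to0
\qquad\text{for all }T>0,\ 2<q<6 .
\end{equation}
\end{definition}

\begin{theorem}\label{t-main}
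Let $\mathcal X$ be as in Assumption~\ref{a-space}. There is a dense $G_\delta$ set $\mathcal G\subset\mathcal X$ such that the following holds for every $f\in\mathcal G$ and every bounded solution $u$ of \eqref{kg} on $t\ge0$.
\begin{enumerate}
\item[(i)] Every localized radiationless solution is zero or a soliton. In particular, this holds for every solution whose trajectory is precompact modulo translations.
\item[(ii)] Let $I_n\subset[0,\infty)$ be any intervals with $|I_n|\to\infty$. After passing to a subsequence, $u$ resolves along some times $t_n\in I_n$.
\item[(iii)] Suppose that \eqref{oneside} holds. Then every radiationless solution is zero or a soliton. Every sequence $t_n\to\infty$ has a subsequence along which $u$ resolves, and the number $J$ depends only on $u$.
\item[(iv)] If \eqref{kg} has no solitons, then $u$ scatters. In particular, under \eqref{coercive} every finite energy solution is global and scatters in both time directions.
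\end{enumerate}
\end{theorem}

We first classify the solutions with $Q\le0$. In the next two lemmas, $f\in C^\infty(\R)$ satisfies \eqref{growth} and vanishes on $[-\delta,\delta]$, and $K=\{|U|\ge\delta\}$.

\begin{lemma}\label{l-tube}
Let $U\in W^{2,\infty}(\R^4)$ solve \eqref{kg}, with $Q\le0$. Suppose that there is a $1$-Lipschitz curve $x(t)$ such that
\[
|U(t,x(t))|=\delta,\qquad|x(t)|\le v|t|+C\ \text{ with }v<1,\qquad K\subset\{|x-x(t)|\le R\}.
\]
Then $U$ is a soliton.
\end{lemma}

\begin{proof}
For smooth convex $\beta$ we have $\Box\beta(U)=\beta'(U)\Box U+\beta''(U)Q\le\beta'(U)\Box U$. Letting $\beta(u)\to|u|$ gives the Kato inequality
\[
P|U|\le|f(U)|\le C1_K .
\]
For $0<\eps<1$, the function
\[
\varphi=\exp\Big(-(1-\eps)\sqrt{1+|x-x_0|^2}-\eps\sqrt{1+(t-t_0)^2}\Big)
\]
satisfies $P\varphi\ge\eps(1-\eps)\varphi$. Testing with it, we obtain
\begin{equation}\label{decay}
\int_{B_1(z_0)}|U|\le C_\eps\int_K\varphi .
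\end{equation}
Take $\eps=1/2$ and interpolate with the $W^{2,\infty}$ bound. Then $U$ and $dU$ decay exponentially in $|x-x(t)|$.

Let $E=\int e$ and $\Pi=\int\pi$. By \eqref{cons}, $\frac d{dt}\int xe=\Pi$, so $Ex(t)=\Pi t+O(1)$. If $E=0$, then $\Pi=0$ and $\int x\cdot\pi$ is bounded. This is impossible, because its derivative $\int(|\nabla U|^2+3U_t^2)-3E$ would have a positive lower bound. Thus $x(t)=t\Pi/E+O(1)$ with $|\Pi/E|<1$. After a Lorentz transformation, and with a new $R$, we have $K\subset\{|x|\le R\}$.

Let $w$ be the convolution of $U$ with $a(t)\chi(x)$, where $\hat a\in C_c^\infty(\R\setminus\{0\})$ and $\chi\in C_c^\infty(B_1)$. By \eqref{decay}, $w$ and its derivatives are $O(e^{-(1-\eps)|x|})$ for every $\eps>0$, uniformly in $t$. For a unit vector $\theta$ and $\xi>R+1$, the plane integral $B(t,\xi)=\int_{\theta\cdot x=\xi}w$ solves $B_{\xi\xi}=(1+\partial_t^2)B$. So for $\xi>\xi_0>R+1$,
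\[
B(\cdot,\xi_0)=\cosh\big((\xi-\xi_0)k\big)B(\cdot,\xi)-\frac{\sinh\big((\xi-\xi_0)k\big)}kB_\xi(\cdot,\xi),\qquad k=\sqrt{1-\omega^2},
\]
where $\omega$ is the time frequency. The two multipliers are entire in $\omega$. Near $\supp\hat a$ we have $\operatorname{Re}k\le k_0<1$. Cut off to such a neighbourhood, the multipliers have kernels of $L^1$ norm $O(\xi^Ce^{k_0\xi})$. Letting $\xi\to\infty$ gives $B(\cdot,\xi_0)=0$.

By Theorem~\ref{t-supp}, $w=0$ for $|x|>R+1$. For such $x$, the bounded function $U(\cdot,x)$ therefore has time spectrum in $\{0\}$, and is constant. So $U_t$ is supported in a cylinder and solves $PU_t=f'(U)U_t$. If $U_t\ne0$, some function $\ell$ as in Theorem~\ref{t-ucp} attains a positive maximum on $\supp U_t$, which contradicts that theorem.
\end{proof}

\begin{lemma}\label{l-liou}
Let $U\ne0$ be radiationless, with $Q\le0$. Suppose that $U$ is localized or that \eqref{oneside} holds. Then $U$ is a soliton.
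\end{lemma}

\begin{proof}
By Proposition~\ref{p-reg}, $U$ is smooth with bounded derivatives. The set $K$ is nonempty, since $U$ is not a free wave. Decrease $\delta$ so that $\pm\delta$ are regular values. On a regular level set we have $\nabla U\ne0$, and the vector field
\[
X=\partial_t-U_t|\nabla U|^{-2}\,\nabla U\cdot\nabla
\]
is tangent to it and has speed at most $1$. Let $(t,x(t))$ be an integral curve in $\{|U|=\delta\}$. By Proposition~\ref{p-reg}(ii), only the last hypothesis of Lemma~\ref{l-tube} remains to be checked.

\smallskip\noindent$\bullet$ Suppose that $U$ is localized. Each point of $K$ is within a bounded distance of a large point. Otherwise translates of $U$ would converge to a nonzero radiationless solution without large points, contrary to Lemma~\ref{l-large}. By that lemma and localization, large points with bounded time difference are a bounded distance apart. So the time slices of $K$ have bounded diameter, and Lemma~\ref{l-tube} applies.

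\smallskip\noindent$\bullet$ Suppose that \eqref{oneside} holds. We claim that $U\ge0$. If $m=\inf U<0$, a limit of translates attains $m$ and still satisfies $Q\le0$. At the minimum point its Hessian is $\sum_i\zeta_i\otimes\zeta_i$, with each $\zeta_i$ in the range of the Hessian. The inequality $Q\le0$ implies that this range contains no timelike covector. So $\Box U=\sum_i\ip{\zeta_i,\zeta_i}\le0$ there. But $\Box U=f(m)-m>0$, which proves the claim.

Let $\Omega$ be the component of $\{U>0\}$ containing the curve. The compact set $K\cap\Omega\cap\{t=0\}$ lies in one component $\Omega_c$ of $\{U\ge c\}$ for some regular value $c\in(0,\delta)$. Cut off the spatial part of $X$ away from the levels $c$ and $\delta$. The resulting flow is complete, advances time at unit rate, and preserves $\{U\ge c\}$ and $K$. Hence $K\cap\Omega\subset\Omega_c$, and every time slice of $\Omega_c$ is connected. These slices have bounded diameter, because $U$ is Lipschitz and $\norm{U(t)}_{L^2}$ is bounded.

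Since $U$ and $dU$ vanish on $\partial\Omega$, the function $1_\Omega U$ is a $W^{2,\infty}$ solution. By Lemma~\ref{l-tube} it is a soliton. A nonnegative soliton is positive by the strong maximum principle, so $\Omega=\R^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
\emph{Step 1: the generic set.} With $B_R$ the ball in $\R^4$, put
\[
\mathsf d_R(U)=\min_{|v|\le1}\norm{(\partial_t+v\cdot\nabla)U}_{H^{-1}(B_R)} .
\]
If $\mathsf d_R(U)=0$ for all $R$, then $U$ is a travelling wave of speed at most $1$. By Lemma~\ref{l-light}, it is zero or a soliton.

For integers $N$ and $R$, let $\mathcal B_{N,R}$ be the set of $f\in\mathcal X$ that admit a radiationless solution of norm at most $N$ with $\mathsf d_R\ge1/R$. Define $\mathcal C_{N,R}$ in the same way, with the solution also required to be $(N,R)$-localized. Both sets are closed by Lemma~\ref{l-comp}. We claim that $\mathcal C_{N,R}$ and $\mathcal B_{N,R}\cap\mathcal O$ have empty interior.

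Suppose that one of them contains a nonempty open set $\mathcal U$. Take $f\in\mathcal U$ and define $f_0$ by $f_0(0)=0$ and
\[
f_0'(u)=\Big(1-\frac\eps{1+u^2}\Big)\big(1-\chi(u/\eps)\big)f'(u),
\]
where $0\le\chi\le1$ is an even cutoff equal to $1$ near $0$. For small $\eps$ we have $f_0\in\mathcal U$. The function $f_0$ is smooth and vanishes near zero. The difference $Mu^2-|f_0'(u)|$ has a positive lower bound outside any neighbourhood of zero. Choose $s\ge s_0$ such that $\mathcal U$ contains every $f_0+h\in\mathcal X$ with $\norm h_{C^{s-1}(\R)}$ small enough.

For each large $n$, build from $f_0$ an $(s,1/n)$-rough function $f^{(n)}$. Take its frequencies so large that all partial sums lie in $\mathcal U$ and $\norm{f^{(n)}-f_0}_{C^{s-1}}\le1/n$. This is possible in the odd spaces too, since each $h_j$ is odd. Apply Lemma~\ref{l-comp} to the partial sums. It gives a radiationless solution $U_n$ for $f^{(n)}$, with the properties that define $\mathcal B_{N,R}$ or $\mathcal C_{N,R}$. By Theorem~\ref{t-grad}, $Q(U_n)\le0$ where $|U_n|>1/n$.

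A subsequence of $U_n$ converges to a solution $U$ for $f_0$ with the same defining properties. Let $\beta$ be convex with $\beta''\in C_c^\infty(\R\setminus\{0\})$. For large $n$,
\[
\Box\beta(U_n)-\beta'(U_n)\big(f^{(n)}(U_n)-U_n\big)=\beta''(U_n)Q(U_n)\le0 .
\]
The left side converges in the sense of distributions, so $\beta''(U)Q(U)\le0$. Since $U$ is smooth, $Q(U)\le0$ everywhere. Lemma~\ref{l-liou} gives $\mathsf d_R(U)=0$, a contradiction.

Let $\mathcal G$ be the complement of the union of all $\mathcal C_{N,R}$ and all $\overline{\mathcal B_{N,R}\cap\mathcal O}$. These sets are closed and nowhere dense, so $\mathcal G$ is a dense $G_\delta$. This proves (i) and the first assertion of (iii).

\emph{Step 2: profiles.} Let $u$ have norm at most $N$, and let $t_n\to\infty$. Along a subsequence, consider nonzero limits $U_j$ of $u(t_n+\cdot,x_{j,n}+\cdot)$ with mutually diverging centres. We call them profiles. They are radiationless by Lemma~\ref{l-comp}.

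By Lemma~\ref{l-large}(b) and the bound on the time derivative, their norms in $L^2([0,T_0+1]\times\R^3)$ are bounded below. The squares of these norms sum to at most $(T_0+1)N^2$. So their number is bounded in terms of $M$ and $N$. Extract profiles until no subsequence yields another. The remainder in \eqref{resolve} then tends to zero in $L^2$ uniformly on unit balls, and it is bounded in $H^1$. Hence \eqref{resolve} holds, and it remains to decide whether the $U_j$ are solitons.

\emph{Step 3: proof of (ii) and (iv).} Consider all subsequences, and all choices of $t_n\in I_n$ with $\operatorname{dist}(t_n,\partial I_n)\to\infty$. Take one with the largest number $J$ of profiles.

Suppose that one profile, say $U_1$, is not localized. Then for each $k$ it has two large points at spatial distance at least $k$, at times within $2T_0$ of some $\tau_k$. Every other profile also has a large point at a time within $T_0$ of $\tau_k$. If $n_k$ grows fast enough, the sequence $t_{n_k}+\tau_k$ is admissible and has at least $J+1$ profiles. This is impossible. So all profiles are localized, and (i) gives (ii).

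If there are no solitons, take $I_n=[t_n/2,2t_n]$ for an arbitrary sequence $t_n\to\infty$. The largest $J$ is zero, so $\norm{u(t)}_{L^4}\to0$. Then $u$ scatters by Lemma~\ref{l-large}(a). Under \eqref{coercive} the energy controls the norm, so all solutions are global and bounded. The Pohozaev identity $\int(\frac16|\nabla\phi|^2+\frac12\phi^2-F(\phi))=0$ excludes solitons. This proves (iv).

\emph{Step 4: proof of (iii).} By Steps 1 and 2, every sequence has a subsequence along which $u$ resolves. Under \eqref{oneside}, nonzero stationary solutions are positive, hence radial and decreasing about some point \cite{LN}. By Lemmas~\ref{l-comp}, \ref{l-large} and~\ref{l-light}, the speeds of solitons of norm at most $N$ stay away from $1$. So the values at $t=0$ of the centred solitons of norm at most $N$ form a set $\mathcal S$ which is precompact in $L^4$ and bounded away from zero. Put
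\[
D_J(t)=\inf_{\phi_j\in\mathcal S,\ x_j\in\R^3}\Big(\Big\Vert u(t)-\sum_{j=1}^J\phi_j(\cdot-x_j)\Big\Vert_{L^4}+\sum_{i\ne j}|x_i-x_j|^{-1}\Big),
\]
where $J$ ranges up to the bound from Step 2. These functions are continuous, and $\min_JD_J(t)\to0$. If $D_J(t_n)\to0$, there are exactly $J$ profiles along $t_n$. So for small $\eps$ and large $t_0$, the closed sets $\{t\ge t_0:D_J(t)\le\eps\}$ are disjoint and cover $[t_0,\infty)$. By connectedness only one of them is nonempty.
\end{proof}

\end{document}
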